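\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Filt}{\mathrm{Filt}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\CC}{\mathbb C}
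\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ps}{\mathrm{ps}}

\title{Grassmann duality for derived categories of quasimap spaces\\ and level correspondence in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Grassmann duality for the derived categories of quasimap spaces. For a vector bundle $E$ of rank $n$ on a curve of any genus and $2r\geq n$, the derived category of the Quot scheme of rank $r$ subsheaves of $E$ has a semiorthogonal decomposition. Its pieces are Quot schemes of rank $n-r$ subsheaves of $E^\vee$ times $2r-n$ symmetric powers of the curve. The theorem holds for families of nodal curves over any base, and it implies that Laumon's space of quasiflags is derived equivalent to its dual. By the same method we extend the level correspondence of Dong and Wen to Seiberg dual pairs of general GIT targets in every genus, as an isomorphism of cohomology groups, and we determine the corrections at the boundary levels.
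\end{abstract}

\tableofcontents

\section{Introduction}

Quantum $K$-theory, founded by Givental \cite{Giv} and Lee \cite{Lee}, counts curves through holomorphic Euler characteristics. Ruan and Zhang \cite{RZ} twisted it by powers of determinant line bundles. These level structures are the Chern--Simons terms of a 3d $\mathcal N=2$ gauge theory. The quasimap version of the theory depends on a presentation of the target as a GIT quotient, and different presentations give different moduli spaces. Seiberg duality \cite{Ah,BCC,Ruan} predicts relations between them.

The basic case is $Gr(r,n)\cong Gr(n-r,n)$. Dong and Wen \cite{DW} proved that the $K$-theoretic $I$-functions of the two presentations agree at levels $l$ and $-l$ when $-r<l<n-r$, and they found correction terms at the two ends of this interval. They left open where the interval comes from, and what the duality should be for a general target. Yan \cite{Yan} extended the correspondence to flag varieties in genus zero. Identities of this kind are wall-crossing formulas for the handsaw quiver, as shown by Hwang--Yi--Yoshida \cite{HYY}, Yoshida \cite{Yos} and Ohkawa--Shiraishi \cite{OS}. Zhang \cite{Zh} proved cohomological Seiberg duality for quivers of type $A$ in genus zero. For a fixed curve of higher genus, the twisted indices of dual theories were matched in physics \cite{CK}. All of these results compare generating series of numerical invariants.

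In this paper we compare the moduli spaces themselves. Let $C$ be a smooth projective curve, $C^{(k)}$ its $k$-th symmetric power, and $E$ a vector bundle of rank $n$ on $C$. Let $\Quot(E,r,d)$ be the derived Quot scheme of subsheaves of $E$ of rank $r$ and degree $-d$. For trivial $E$ this is the space of quasimaps from $C$ to $Gr(r,n)$.

\begin{Theorem}[Grassmann duality]\label{A}
Let $0<r<n$ and $\delta=2r-n\geq0$. There is a semiorthogonal decomposition
\[
D^b\big(\Quot(E,r,d)\big)=\Big\langle D^b\big(C^{(k_1)}\times\dots\times C^{(k_\delta)}\times\Quot(E^\vee,n-r,\,d+\deg E-|\vec k|)\big):\ \vec k\in\mathbb Z_{\geq0}^{\delta}\Big\rangle ,
\]
where $|\vec k|=\sum k_i$. The same holds for perfect complexes. In particular, for $n=2r$ the two Quot schemes are derived equivalent.
\end{Theorem}

For $2r\le n$ one exchanges $E$ and $E^\vee$. Theorem \ref{main} is the version for families of marked nodal curves over an arbitrary base. It applies to moduli of stable quasimaps, and to Grassmann bundles over other GIT quotients.

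The closest earlier result is due to Toda \cite{Toda}; see also Marian--Negu\c t \cite{MN}. It concerns zero-dimensional quotients. For a vector bundle this is the extreme case $r=n$, where the Grassmannian is a point. For quotients of positive rank, tautological bundles on $\bP^1$ are studied in \cite{GLS} and the birational geometry in \cite{GI}. We know of no earlier comparison of the two derived categories.

We now turn to general targets. Let $W,E,F$ be representations of a reductive group $H$, with $\dim E=n$ and $\dim F=f$. Let $S$ and $Q$ be vector spaces of dimensions $r$ and $n-r$. The Seiberg dual pair is
\begin{align*}
X^+&=\big(W\oplus\Hom(F,S)\oplus\Hom(S,E)\big)/\!/\big(H\times\GL(S)\big),\\
X^-&=\{(w,\mu,\varphi)\in W\oplus\Hom(F,E)\oplus\Hom(E,Q):\varphi\mu=0\}/\!/\big(H\times\GL(Q)\big).
\end{align*}
This includes the mutation of a quiver at any vertex without loops. We assume that the two stability characters correspond under $\det S\otimes\det Q=\det E$, that the actions on the semistable loci are free, and that $Q=E/S$ identifies $X^+$ and $X^-$ with one variety $X$. The equation $\varphi\mu=0$ is imposed in the derived sense.

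Let $\cQ^{0+}_{g,m}(X^\pm,\beta)$ be the moduli stacks of stable quasimaps \cite{CKM}, with their derived structures. Their structure sheaves represent the virtual structure sheaves \cite{CFK}. For a representation $R$, the level structure is $\cD^{R,l}=(\det R\pi_*R)^{-l}$, where $\pi$ is the universal curve and $R$ also denotes the associated bundle.

\begin{Theorem}[Level correspondence]\label{B}
Let $\cG$ be a tensor product of pull-backs $ev_i^*$ of perfect complexes on $X$, powers of cotangent line bundles, and level structures for representations of $H$. If
\[
f-r<l<n-r,
\]
then for all $g,m,\beta$ there is a canonical isomorphism
\[
R\Gamma\big(\cQ^{0+}_{g,m}(X^+,\beta),\ \cD^{S,l}\otimes\cG\big)\cong
R\Gamma\big(\cQ^{0+}_{g,m}(X^-,\beta),\ \cD^{Q,-l}\otimes\cD^{E,l}\otimes\cG\big).
\]
It is equivariant for torus actions and for permutations of the markings. Hence the permutation-equivariant $K$-theoretic quasimap invariants with these levels agree in every genus.
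\end{Theorem}

So the level of the dualized vertex changes sign, and the level of $E$ is shifted by $l$. At the boundary levels $l=f-r$ and $l=n-r$, for $f\le n$, Theorem \ref{level} gives the corrections in terms of symmetric powers of the curve. For $C=\bP^1$ they are the coefficients found in \cite{DW}. Theorem \ref{level} also applies to a fixed curve, where cohomology groups of this kind are the twisted Hilbert spaces of \cite{BF}. We do not treat levels outside the closed interval, and the decomposition of categories concerns the case $F=0$.

Theorem \ref{A} can be iterated. Fix positive integers with $n=n_1+\dots+n_h$. Let $\Fl^+_{\vec d}$ be the derived scheme of chains of generically injective maps of vector bundles $S_1\to\dots\to S_{h-1}\to E$ on $C$, where $S_i$ has rank $n_1+\dots+n_i$ and degree $\deg E-d_i$. Let $\Fl^-_{\vec d}$ parametrize chains of generically surjective maps of vector bundles $E\to Q_1\to\dots\to Q_{h-1}$, where $Q_i$ has rank $n_{i+1}+\dots+n_h$ and degree $d_i$.

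\begin{Theorem}\label{C}
Suppose $n_1\geq\dots\geq n_h$. Let $\Lambda$ be the multiset which contains $\alpha_{ij}=e_i+\dots+e_{j-1}\in\mathbb Z^{h-1}$ with multiplicity $n_i-n_j$, for each $i<j$. Then
\[
D^b(\Fl^+_{\vec d})=\Big\langle D^b\Big(\prod_{\alpha\in\Lambda}C^{(k_\alpha)}\times\Fl^-_{\vec d-\sum k_\alpha\alpha}\Big):\ \vec k\in\mathbb Z_{\geq0}^{\Lambda}\Big\rangle .
\]
In particular, Laumon's space of complete quasiflags is derived equivalent to its dual.
\end{Theorem}

For the trivial bundle on $\bP^1$, the last two spaces are small resolutions of Drinfeld's compactification \cite{Kuz}. Their equivalence is an instance of the conjecture of Bondal--Orlov and Kawamata on flops.

Both quasimap spaces are open in the stack $M$ of generically surjective maps $E\to Q$, where the sheaf $Q$ may have torsion. On one side the map is surjective. On the other side $Q$ is locally free, as in the stable pairs of \cite{BDW}. The proofs rest on the following description of $M$, made precise in Proposition \ref{charts}.

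\begin{Proposition}
Locally on the base, $M$ is covered by open substacks on which it is, together with the two quasimap spaces, a derived base change of the wall-crossing for the handsaw quiver with framings $r$ and $n-r$.
\end{Proposition}

This explains the interval. Scaling a skyscraper summand of $Q$ assigns weights to complexes on $M$. The two derived categories are the windows of $r$ and of $n-r$ consecutive weights, and the level $l$ line bundle has weight $l$.

Section \ref{local} treats the handsaw quiver. Its semiorthogonal decomposition is due to Toda \cite{Toda}, who also glued Hall products over a curve. We include a short proof in the form we need, by the method of \cite{SV,HLS}. The local cohomology argument follows \cite{Tel,HL}. In Section \ref{global} we define $M$, construct the charts, and prove the three theorems.

\medskip\noindent{\bf Conventions.} We work over $\CC$ and put $s=n-r$, so that $r,s\ge1$. Stacks are derived Artin stacks, locally almost of finite type. Fibre products and functors are derived, and categories are stable $\infty$-categories. $D^b$ denotes complexes with bounded coherent cohomology. A subcategory generated by some objects means their thick closure. In $\langle\mathcal A_1,\mathcal A_2,\dots\rangle$ there are no morphisms from $\mathcal A_j$ to $\mathcal A_i$ for $i<j$.

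\section{The class of window categories}\label{local}

\subsection{The proof of decompositions}

Let $V$ be a vector space of dimension $N$ and $G=\GL(V)$. The representations of the handsaw quiver \cite{Nak} are the triples
\[
(t,u,v)\in Y=\End(V)\oplus\Hom(\CC^r,V)\oplus\Hom(V,\CC^s).
\]
Put $\cY_N=[Y/G]$ and $Z_N=\Spec\CC[Y]^G$. Let $\cY_N^+$ be the open substack where the image of $u$ generates $V$ under $t$. Let $\cY_N^-$ be the open substack where $\ker v$ contains no nonzero $t$-invariant subspace. These are the two GIT quotients. They are smooth quasi-projective varieties on which $\det V$ or its inverse is ample. Transposition replaces $V$ by $V^*$ and exchanges $(r,+)$ with $(s,-)$.

For $\chi=(\chi_1\geq\dots\geq\chi_N)$ let $V_\chi$ be the irreducible representation of highest weight $\chi$, viewed as a vector bundle. For a nonempty interval $I\subset\mathbb Z$, let $\cW_N(I)\subset\Perf(\cY_N)$ be generated by the $V_\chi$ with $\chi\in I^N$.

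Let $\cT_k=[\mathfrak{gl}_k/\GL_k]$. The characteristic polynomial $\cT_k\to\bA^{(k)}=\Sym^k\bA^1$ pushes $\cO$ forward to $\cO$. Fix $V_1\subset V$ of dimension $k$, with quotient $V_2$ and stabilizer $P$. Put
\[
Y_k=\{(t,u,v):tV_1\subset V_1,\ v|_{V_1}=0\},\qquad \cS_k=[Y_k/P].
\]
We obtain a diagram over $Z_N$,
\begin{equation}\label{locdiag}
\bA^{(k)}\times\cY_{N-k}\longleftarrow\cT_k\times\cY_{N-k}\xleftarrow{\ \gr\ }\cS_k\xrightarrow{\ p\ }\cY_N .
\end{equation}
The map $p$ is proper, and direct sum gives a section $\sigma$ of $\gr$. Sheaves on $\cT_k\times\cY_{N-k}$ are graded by the cocharacter $\lambda$ which has weight $1$ on $V_1$ and weight $0$ on $V_2$. Only weight zero contributes to their cohomology.

\begin{Lemma}\label{attract}
Let $\Omega\subset\cT_k\times\cY_{N-k}$ be open. Let $\cF$ be a vector bundle on $\gr^{-1}\Omega$ such that $\sigma^*\cF$ has $\lambda$-weights $\le0$. Then $R\Gamma(\gr^{-1}\Omega,\cF)\to R\Gamma(\Omega,\sigma^*\cF)$ is an isomorphism. Both sides vanish if all weights are negative.
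\end{Lemma}

\begin{proof}
To compute $\gr_*\cF$, take sections along the fibres of the linear projection $Y_k\to Y^\lambda$, and then the Lie algebra cohomology of $\mathfrak u=\Hom(V_2,V_1)$. The fibre coordinates and $\mathfrak u^*$ have weight $-1$. So the weight zero part of this complex is the weight zero part of $\sigma^*\cF$.
\end{proof}

Let $\cW^{(k)}_{N-k}(I)\subset\Perf(\bA^{(k)}\times\cY_{N-k})$ be generated by the $V_{\chi'}$ with $\chi'\in I^{N-k}$. Given an integer $a$, define
\begin{equation}\label{hall}
\Psi_k(\cF)=p_*\big(\cF|_{\cS_k}\otimes(\det V_1)^a\big),\qquad\cF\in\Perf(\bA^{(k)}\times\cY_{N-k}).
\end{equation}

\begin{Proposition}[Toda]\label{locsod}
Suppose $c-a\geq s$. Then $\Psi_k$ is fully faithful on $\cW^{(k)}_{N-k}([a+1,c])$, and
\[
\cW_N([a,c])=\big\langle\Psi_k\,\cW^{(k)}_{N-k}([a+1,c]):\ k=N,\dots,1,0\big\rangle .
\]
\end{Proposition}

\begin{proof}
Let $\cW^{<k}$ be generated by the $V_\psi$ with $\psi\in[a,c]^N$ having fewer than $k$ entries equal to $a$. Take a dominant $\chi'\in[a+1,c]^{N-k}$ and put $\chi=(\chi',a,\dots,a)$. The quotient of $V_\chi$ of lowest $\lambda$-weight is $V_{\chi'}\otimes(\det V_1)^a$. By adjunction we get a map $V_\chi\to\Psi_k(V_{\chi'})$. We claim that
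\begin{equation}\label{cone}
\operatorname{Cone}\big(V_\chi\to\Psi_k(V_{\chi'})\big)\in\cW^{<k}.
\end{equation}

Use the Koszul resolution of $G\times_PY_k$ in $G/P\times Y$. Its terms are $\bigwedge^m(V_1\otimes V_2^*\oplus V_1^{\oplus s})$. By the Borel--Weil--Bott theorem, the term $m=0$ contributes $V_\chi$. The terms with $m>0$ contribute shifts of bundles $V_\psi$ such that $\psi+\rho$ is a permutation of $\chi+\gamma+\rho$. Here $\rho=(N-1,\dots,0)$, and $\gamma$ is a sum of $m$ weights taken from the following list: each $e_j-e_i$ with $i\leq N-k<j$ once, and each $e_j$ with $j>N-k$ repeated $s$ times.

For $i\le N-k$, the $i$-th entry of $\chi+\gamma+\rho$ lies in $[a+1,\,c+N-1]$. For $j>N-k$, the $j$-th entry lies in $[a,\,a+(N-k)+s+(k-1)]\subset[a,\,c+N-1]$. Hence $\psi\in[a,c]^N$.

Let $\gamma'$ be the part of $\gamma$ made of roots. Then $\rho+\gamma'$ is the score sequence of a tournament, so any $k$ of its entries add up to at least $\binom k2$. Any $k$ entries of $\chi$ add up to more than $ka$, unless they are the last $k$. The last $k$ entries of $\gamma$ add up to $m>0$. So any $k$ entries of $\chi+\gamma+\rho$ add up to more than $ka+\binom k2$. Therefore $\psi$ has fewer than $k$ entries equal to $a$, which proves \eqref{cone}.

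By induction on $k$, the images of $\Psi_0,\dots,\Psi_{k-1}$ generate $\cW^{<k}$, and all the images together generate $\cW_N([a,c])$.

Let $\cF=V_{\eta}$ be a generator of $\cW^{(k)}_{N-k}([a+1,c])$. By adjunction,
\[
\RHom(V_\psi,\Psi_k\cF)=R\Gamma\big(\cS_k,\ V_\psi^*\otimes(\det V_1)^a\otimes\cF\big).
\]
If $V_\psi$ is a generator of $\cW^{<k}$, all its $\lambda$-weights exceed $ka$, and this complex vanishes by Lemma \ref{attract}. This gives semiorthogonality. For $\psi=\chi$, the same lemma identifies the complex with $\RHom(V_{\chi'},\cF)$, computed on $\cT_k\times\cY_{N-k}$ or equivalently on $\bA^{(k)}\times\cY_{N-k}$. With this identification the composite
\[
\RHom(V_{\chi'},\cF)\to\RHom(\Psi_kV_{\chi'},\Psi_k\cF)\to\RHom(V_\chi,\Psi_k\cF)
\]
is the identity. The second arrow is an isomorphism by \eqref{cone}. So the first is one too.
\end{proof}

\subsection{Restriction and boundary cases}

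Let $\cY_{\leq k}\subset\cY_N$ be the open substack where the largest $t$-invariant subspace of $\ker v$ has dimension at most $k$. Thus $\cY_{\le0}=\cY_N^-$. The preimage of $\cY_{\le k}$ under $p$ is $\cS_k^-=\gr^{-1}(\cT_k\times\cY^-_{N-k})$.

On $\cS_k^-$ the subspace $V_1$ is determined by $(t,u,v)$. Moreover the map
\[
\Hom(V_1,V_2)\to Y/Y_k=\Hom(V_1,V_2)\oplus\Hom(V_1,\CC^s),\qquad h\mapsto(th-ht,\,vh),
\]
is injective there. Indeed, the image of an element of its kernel is $t$-invariant and killed by $v$. So $p:\cS_k^-\to\cY_{\leq k}$ is a closed immersion of smooth stacks, with complement $\cY_{\le k-1}$. Its normal bundle $\nu_k$ is the cokernel of this map. It has rank $ks$ and $\lambda$-weight $-1$. The right adjoint of $p_*$ is $p^!=p^*(-)\otimes\det\nu_k[-ks]$.

\begin{Lemma}\label{loccoh}
If $\chi_1\leq s$, the natural maps
\[
R\Gamma_{\cS_k^-}(\cY_{\leq k},V_\chi)\longleftarrow R\Gamma(\cS_k^-,p^!V_\chi)\longrightarrow R\Gamma(\cT_k\times\cY_{N-k}^-,\sigma^*p^!V_\chi)
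\]
are isomorphisms. If $\chi_1<s$, these complexes vanish for $k>0$, and $R\Gamma(\cY_N,V_\chi)=R\Gamma(\cY^-_N,V_\chi)$.
\end{Lemma}

\begin{proof}
Local cohomology has an exhaustive increasing filtration with graded pieces $R\Gamma(\cS_k^-,p^!V_\chi\otimes\Sym^m\nu_k)$ for $m\geq0$. The $\lambda$-weights of the $m$-th bundle are at most $k\chi_1-ks-m$. Now apply Lemma \ref{attract}.
\end{proof}

\begin{Corollary}\label{locwin}
Restriction $\cW_N(I)\to\Perf(\cY_N^-)$ is an equivalence if $I$ has $s$ elements. Restriction $\cW_N(I)\to\Perf(\cY_N^+)$ is an equivalence if $I$ has $r$ elements.
\end{Corollary}

\begin{proof}
Let $I=[c-s+1,c]$. For $\chi,\psi\in I^N$, all weights of $V_\psi^*\otimes V_\chi$ have entries less than $s$. So restriction is fully faithful by Lemma \ref{loccoh}.

For $k>0$ the image of $\Psi_k$ vanishes on $\cY_N^-$. Apply Proposition \ref{locsod} for $a=c-s,\,c-s-1,\dots$. It shows that the image of $\cW_N(I)$ contains $(\det V)^a$ for all $a\leq c$. These line bundles generate $\Perf(\cY_N^-)$ by ampleness. The second statement follows by transposition.
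\end{proof}

\subsection{Examples}

\begin{Example}
For $N=1$, the varieties $\cY_1^\pm$ are $\bA^1$ times the two sides of the standard flip with exceptional loci $\bP^{r-1}$ and $\bP^{s-1}$. The object $\Psi_1(\cO)$ is the Koszul complex of $v$, with terms built from $V^a,\dots,V^{a+s}$. The bundle $V^l$ restricts to $\cO(l)$ on $\bP^{r-1}$ and to $\cO(-l)$ on $\bP^{s-1}$. Neither has higher cohomology exactly when $-r<l<s$.
\end{Example}

\begin{Example}
Take $C=\bP^1$, $E=\cO^3$, $r=2$ and $d=1$. The dual Quot schemes of degrees $1$ and $0$ are $\bP^5$ and $\bP^2$. The scheme $\Quot(E,2,1)$ is the blow-up of $\bP^5$ along $\bP^1\times\bP^2$. Here Theorem \ref{A} has the form of Orlov's blow-up formula.
\end{Example}

\section{Quasimap spaces with level structure}\label{global}

\subsection{Definitions}

Let $\pi:C\to B$ be a family of prestable marked curves over a stack $B$, with relative dualizing sheaf $\omega$. Let $C^\circ$ be the complement of the nodes and markings. Let $E$ be a vector bundle of rank $n$ on $C$. Products of stacks over $B$ are taken over $B$. A family of sheaves means a perfect complex whose restriction to each geometric fibre is a sheaf.

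Let $C^{(k)}\to B$ parametrize effective divisors $D\subset C^\circ$ of degree $k$. For a line bundle $L$ on the curve, $\Nm(L)$ denotes its norm along $D$. Let $\Tor_k$ be the stack of sheaves $T$ of length $k$ on the fibres of $C^\circ$. The support map $\Tor_k\to C^{(k)}$ has the section $D\mapsto\cO_D$.

\begin{Definition}
Let $M\to B$ be the stack of pairs $x=(Q,\ \varphi:E\to Q)$ of the following kind. Here $Q$ is a family of sheaves. On each fibre, outside a finite subset of $C^\circ$, $Q$ is locally free of rank $s$ and $\varphi$ is surjective. Define $S$ by the exact triangle $S\to E\to Q$. Let $M^+$ be the open substack where $\varphi$ is surjective, and $M^-$ the one where $Q$ is locally free.
\end{Definition}

The stack $M$ is open in the total space of $R\pi_*(E^\vee\otimes Q)$ over the stack of such sheaves $Q$. On $M^+$ the complex $S$ is a vector bundle of rank $r$. So $M^+$ parametrizes quasimaps $S\to E$ to the Grassmann bundle, and $M^-$ parametrizes quasimaps $Q^\vee\to E^\vee$ to its dual presentation.

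At every point of $M$ the derived dual $S^\vee$ is a sheaf. Hence
\begin{equation}\label{dual}
(S\to E\to Q)\longmapsto(Q^\vee\to E^\vee\to S^\vee)
\end{equation}
identifies $M$ with the analogous stack for $E^\vee$, exchanging $(r,+)$ and $(s,-)$.

For $T\in\Tor_k$ write $x\oplus T=(Q\oplus T,(\varphi,0))$. Let $\Filt_k$ parametrize points of $M$ together with an exact sequence $0\to T\to Q\to Q'\to0$, where $T\in\Tor_k$. We have
\begin{equation}\label{globdiag}
C^{(k)}\times M\longleftarrow\Tor_k\times M\xleftarrow{\ \gr\ }\Filt_k\xrightarrow{\ p\ }M ,
\end{equation}
where $\gr$ remembers $T$ and $E\to Q'$, and $p$ remembers $E\to Q$. Direct sum gives a section $\sigma$ of $\gr$. We define $\Psi_k$ by \eqref{hall}, with $\pi_*T$ in place of $V_1$.

Let $x$ be a $\CC$-point of $M$. Let $Q_{\rm tor}\subset Q$ be the torsion subsheaf and $Q_0$ the image of $E$ in $Q/Q_{\rm tor}$. Let $\Delta=\sum_z\Delta_z\,z$ be the sum of the cycles of $Q_{\rm tor}$ and $(Q/Q_{\rm tor})/Q_0$. Put
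\[
x^{\ps}=(E\twoheadrightarrow Q_0)\oplus\bigoplus\nolimits_z\cO_z^{\oplus\Delta_z}.
\]
The point $x$ degenerates to $x^\ps$: split off these two torsion sheaves, and then pass to their composition factors. The operation $x\mapsto x^\ps$ preserves $\det Q$ and commutes with \eqref{dual}.

\begin{Definition}
An open substack $U\subset M$ is \emph{saturated} if $x\in U$ is equivalent to $x^\ps\in U$. We put $U^\pm=U\cap M^\pm$ and
\[
U_k=\{(D,x)\in C^{(k)}\times M:\ x\oplus\cO_D\in U\}.
\]
This is a saturated open substack for the base $C^{(k)}$. Iterating defines $U_{\vec k}\subset C^{(k_1)}\times\dots\times C^{(k_\delta)}\times M$.
\end{Definition}

\begin{Definition}
Let $\cF$ be a perfect complex on $U$, or on a closed substack of $U$. It \emph{has weights in $I$} if, at every $\CC$-point of the form $x\oplus\cO_z$, the group $\CC^*$ scaling $\cO_z$ acts on the derived fibre of $\cF$ with weights in $I$. Let $\cW(U,I)\subset\Perf(U)$ be the subcategory of such complexes.
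\end{Definition}

The line bundle $\cD=\det R\pi_*Q$ has weight $1$. Pull-backs from $B$ and evaluation classes at the markings have weight $0$. The duality \eqref{dual} changes the sign of weights.

\subsection{Handsaw charts}

\begin{Proposition}\label{charts}
Locally in the smooth topology of $B$, the stack $M$ is covered by saturated open substacks of the form
\[
U\cong\Spec R\times_{Z_N}\cY_N ,
\]
where $R$ is a derived ring almost of finite type, with the following properties.
\begin{itemize}
\item[(i)] $U^\pm$ is the preimage of $\cY_N^\pm$. The point $x^\ps$ is the closed point of the fibre of $U\to\Spec R$ through $x$.
\item[(ii)] The part of \eqref{globdiag} over $U$ and $U_k$, including $\sigma$, is the base change of \eqref{locdiag} along $\Spec R\to Z_N$. The bundle $\pi_*T$ corresponds to $V_1$.
\end{itemize}
The resulting presentations of $U_k$, and of all $U_{\vec k}$, again have these properties.
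\end{Proposition}

We call such a $U$ a \emph{chart}.

\begin{proof}
The statement is stable under base change, and the stack of all pairs $(C,E)$ is smooth. So we may assume that $B$ is a smooth affine scheme and that $C$ has a relatively ample line bundle $\cO(1)$. Fix $x_0\in M$ over $b\in B$. We shrink $B$ around $b$ when needed.

\emph{Step 1: reduction to torsion sheaves.} Let $A=\cO(-j)^{\oplus s}$ with $j\gg0$, and choose a general map $A_b\to E_b$. It is the inclusion of a subbundle, since its degeneracy locus has expected codimension $r+1\geq2$. Its composite with the map $\varphi$ of $x_0$ is an isomorphism at the nodes, the markings and the generic points. As $H^1(E_b(j))=0$, it extends to an exact sequence of vector bundles on $C$,
\[
0\to A\to E\to A'\to0 .
\]
Also $\Hom(A'_b,A_b)\subset\Hom(E_b,A_b)=0$. Hence $\mathbb E=R\pi_*\mathcal Hom(A',A)[1]$ is a vector bundle on $B$. The extension class is a section $e$ of $\mathbb E$.

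Taking cones identifies complexes under $A$ with complexes over $A[1]$, and it sends $E$ to $e:A'\to A[1]$. So a map $E\to Q$ is the same as a factorization
\[
A'\xrightarrow{\ u\ }\widetilde T\xrightarrow{\ v\ }A[1]
\]
of $e$, where $\widetilde T=\operatorname{Cone}(A\to Q)$. Let $\mathcal X$ be the stack of all triples $(\widetilde T,u,v)$ with $\widetilde T\in\Tor_N$, where $N$ is the length of $Q/A$ at $x_0$. It is a vector bundle over $\Tor_N$, hence smooth. Thus the derived fibre of
\[
\mathcal X\to\mathbb E,\qquad(\widetilde T,u,v)\mapsto vu,
\]
over $e$ is an open substack of $M$. It is the one where $A\to Q$ is injective with cokernel in $\Tor_N$.

\emph{Step 2: a coordinate.} Choose an affine open $\Omega\subset C^\circ$ containing the support of $\widetilde T$ at $x_0$, with trivializations of $A$ and $A'$. After shrinking $\Omega$, choose a relative \'etale coordinate $t:\Omega\to\bA^1$ which is injective on this support. Let $\Sigma\subset\Omega^{(N)}$ be an affine neighbourhood of the support divisor, so small that $t$ embeds every $D\in\Sigma$ into $\bA^1$. Then $D\mapsto t(D)$ defines an \'etale map $\Sigma\to B\times\bA^{(N)}$.

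A family of sheaves with support divisor $D$ is an $\cO_D$-module by the Cayley--Hamilton theorem, and $\cO_D\cong\cO_{t(D)}$. Therefore $\widetilde T\mapsto(V=\pi_*\widetilde T,\ t)$ gives $\Tor_N|_\Sigma\cong\Sigma\times_{\bA^{(N)}}\cT_N$. The trivializations, the form $dt$ and Serre duality give
\[
\Hom(A',\widetilde T)=\Hom(\CC^r,V),\qquad\Ext^1(\widetilde T,A)=\Hom(V,\CC^s),
\]
functorially in $\widetilde T$. Hence
\[
\mathcal X|_\Sigma=\Spec R_0\times_{Z_N}\cY_N,\qquad\Spec R_0=\Sigma\times_{\bA^{(N)}}Z_N .
\]
By flat base change, $R_0$ is the ring of functions on $\mathcal X|_\Sigma$. So the map to the affine scheme $\mathbb E$ factors through $\Spec R_0$. Let $\Spec R=\Spec R_0\times_{\mathbb E}B$ be the derived fibre over $e$. Then $U=\Spec R\times_{Z_N}\cY_N$ is open in $M$ and contains $x_0$. It is saturated, because $x$ and $x^\ps$ have the same map $A\to Q$ outside $\Delta$ and the same cycle of $Q/A$.

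\emph{Step 3: the properties.} Since $A$ is locally free, a torsion subsheaf $T\subset Q$ injects into $\widetilde T$. Conversely, a lift of $T\subset\widetilde T$ to $Q$ is a null-homotopy of $v|_T$. The quotient $Q/T$ then corresponds to $\widetilde T/T$ with the induced maps, and these have the same composite $vu$. So \eqref{globdiag} is obtained by imposing $vu=e$ on the corresponding diagram of smooth stacks of triples. Step 2 applies to $T$ and $\widetilde T/T$ as well, and identifies that diagram with the base change of \eqref{locdiag} to $\Spec R_0$. This proves (ii).

We have just seen that torsion subsheaves of $Q$ correspond to invariant subspaces of $\ker v$. Also $\operatorname{coker}\varphi=\operatorname{coker}(A'\to\widetilde T)$. This identifies $U^\pm$. The triple of $x^\ps$ is the direct sum of a triple in $\cY^+\cap\cY^-$ and of one-dimensional triples with $u=v=0$. It is semisimple, so its orbit is closed. Since $x$ degenerates to $x^\ps$, (i) follows.

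For $U_{\vec k}$ the same description applies. The only change is that the cycle of $Q/A$ plus the given divisors is required to lie in $\Sigma$.
\end{proof}

By (i), the saturated open substacks of a chart are the preimages of the open subsets of $\Spec R$. Every $x^\ps$ comes from a point of $M^+$: take for $S$ the kernel of a surjection $\ker(E\to Q_0)\to\cO_\Delta$. Charts are quasi-compact. So if $U$ is saturated and $U^+$ is quasi-compact, then $U$ and all $U_{\vec k}$ are quasi-compact, and $U_{\vec k}$ is empty for large $|\vec k|$.

\begin{Lemma}\label{gen}
Let $U'$ be a chart, or a closed substack of a chart. A perfect complex on $U'$ has weights in $I$ if and only if it lies in the subcategory generated by the $V_\chi$ with $\chi\in I^N$.
\end{Lemma}

\begin{proof}
A splitting $x\oplus\cO_z$ gives a splitting $V=V'\oplus\CC$. So these $V_\chi$ have weights in $I$.

Conversely, let $\cF$ have weights in $I$ and Tor-amplitude in $[i,j]$. A closed point $x=x^\ps$ has stabilizer $\prod_z\GL(\Delta_z)$, and each coordinate cocharacter of this group scales one summand $\cO_z$. So every irreducible summand of $H^j(\cF|_x)$ has a highest weight with entries in $I$. It therefore occurs in $V_\chi|_x$ for some $\chi\in I^N$: add entries from $I$ and reorder.

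The stack $U'$ is the quotient of an affine derived scheme by a reductive group, so the $V_\chi$ are projective. Hence a sum of such $V_\chi[-j]$ maps to $\cF$, surjectively on $H^j$ near $x$. By quasi-compactness there is a finite sum $\mathcal P$ of them and a map $\mathcal P[-j]\to\cF$ which is surjective on $H^j$ everywhere. If $i=j$, this map splits. Otherwise its cone has weights in $I$ and Tor-amplitude in $[i,j-1]$, and we conclude by induction.
\end{proof}

\subsection{Derived categories in Grassmann duality}

\begin{Theorem}\label{main}
Let $U\subset M$ be saturated and quasi-compact.
\begin{itemize}
\item[(a)] Restriction $\cW(U,I)\to\Perf(U^+)$ is an equivalence if $|I|=r$. Restriction $\cW(U,I)\to\Perf(U^-)$ is an equivalence if $|I|=s$.
\item[(b)] If $c-a\geq s$, the functors $\Psi_k$ are fully faithful on $\cW(U_k,[a+1,c])$, and
\[
\cW(U,[a,c])=\big\langle\cW(U_k,[a+1,c]):\ k=\dots,2,1,0\big\rangle .
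\]
\item[(c)] If $\delta=r-s\geq0$, there are decompositions, in decreasing lexicographic order,
\[
\Perf(U^+)=\big\langle\Perf(U^-_{\vec k}):\vec k\in\mathbb Z^\delta_{\geq0}\big\rangle,\qquad
D^b(U^+)=\big\langle D^b(U^-_{\vec k}):\vec k\in\mathbb Z^\delta_{\geq0}\big\rangle .
\]
\end{itemize}
\end{Theorem}

\begin{proof}
First let $U$ be a chart. The stacks $U$, $U^\pm$ and $U_k$ are affine over their models in Section \ref{local}. So $\Perf(U^\pm)$ is generated by pull-backs from the model, and by Lemma \ref{gen} the same holds for the windows. The complex $\RHom$ between two pull-backs is obtained from the one on the model by applying $-\otimes_{\cO(Z_N)}R$. By Proposition \ref{charts}(ii) and base change, $\Psi_k$ commutes with pull-back. Thus full faithfulness, semiorthogonality and generation carry over from Corollary \ref{locwin} and Proposition \ref{locsod}. This proves (a) and (b) for charts.

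Having weights in $I$ is a pointwise condition. So all categories in (a) and (b) satisfy descent for smooth covers of $B$ and for covers by saturated open substacks, and the functors commute with restriction. Charts are stable under affine base change and under passing to affine open subsets of $\Spec R$. A morphism of sheaves of categories which is locally an equivalence, or locally fully faithful, is so globally. This gives (a), and full faithfulness in (b).

The decomposition in (b) says that the forgetful functor to $\cW(U,[a,c])$, from objects with a finite filtration whose $k$-th graded piece lies in the image of $\Psi_k$, is an equivalence. So it is local as well; compare \cite{AE}. The length of the filtration is bounded because $U$ is quasi-compact.

For (c), start from $\Perf(U^+)=\cW(U,[0,r-1])$. Apply (b) with $c=r-1$ and $a=0,1,\dots,\delta-1$, enlarging the base by one symmetric power each time. The resulting pieces are $\cW(U_{\vec k},[\delta,r-1])$. By (a) they equal $\Perf(U_{\vec k}^-)$.

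It remains to treat $D^b$. Passing to ind-completions on charts and gluing gives the same decomposition for quasi-coherent complexes. We must show that its embedding and projection functors preserve $D^b$, and we may do this on a chart. Choose a closed immersion $\Spec R\to\bA^j\times Z_N$ over $Z_N$. Our functors are base changes of $\cO(Z_N)$-linear functors which preserve colimits. So they commute with push-forward along this immersion. A complex lies in $D^b$ if and only if its push-forward does. Over $\bA^j\times Z_N$ all the spaces in (c) are smooth varieties. There $D^b=\Perf$, which the functors preserve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $B$ to be a point, with no markings. Let $U$ be the locus where $\deg Q=d+\deg E$. Then $U^+=\Quot(E,r,d)$, which is quasi-compact, and the $U_{\vec k}^-$ are the stated products.
\end{proof}

\subsection{Level correspondence in Seiberg duality}

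Suppose that $C$ also carries a vector bundle $F$ of rank $f$ and a map $\mu:F\to E$. Let $M(\mu)\subset M$ be the derived zero locus of the section $\varphi\mu$ of $K=R\pi_*(F^\vee\otimes Q)$. Then $M^+(\mu)$ parametrizes factorizations $F\to S\to E$ of $\mu$, and $M^-(\mu)$ parametrizes maps $\varphi:E\to Q$ with $\varphi\mu=0$.

Let $U$ be saturated and quasi-compact, and let $\cG$ be a perfect complex of weight $0$ on $U(\mu)$. Let $\cG_k$ be its pull-back to $U_k(\mu)$ along $(D,x)\mapsto x\oplus\cO_D$. On $U_k$, the symbols $S$, $Q$ and $\cD$ refer to $x$. Put
\begin{align*}
\bH&=R\Gamma\big(U(\mu),\ \cD^l\otimes\cG\big),\\
\bH_k^+&=R\Gamma\big(U_k^+(\mu),\ \cD^l\otimes\cG_k\otimes\Nm(\det F\otimes\det S^{-1})\big)[k(f-r)],\\
\bH_k^-&=R\Gamma\big(U_k^-(\mu),\ \cD^l\otimes\cG_k\otimes\Nm(\det Q\otimes\omega^{-s})\big)[-ks].
\end{align*}
Thus $\bH_0^\pm$ is the cohomology of $\cD^l\otimes\cG$ on the quasimap space $U^\pm(\mu)$.

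\begin{Theorem}\label{level}\leavevmode
\begin{itemize}
\item For $l>f-r$, restriction $\bH\to\bH_0^+$ is an isomorphism. For $l=f-r$, the complex $\bH$ has a finite filtration with graded pieces $\bH_k^+$, $k\geq0$.
\item For $l<n-r$, restriction $\bH\to\bH_0^-$ is an isomorphism. For $l=n-r$, the complex $\bH$ has a finite filtration with graded pieces $\bH_k^-$, $k\geq0$.
\end{itemize}
In particular $\bH_0^+\cong\bH_0^-$ for $f-r<l<n-r$. All of this is natural in the data, and hence equivariant for their symmetries.
\end{Theorem}

\begin{proof}
\emph{Step 1: weights.} Let $\cF$ be the push-forward of $\cD^l\otimes\cG$ to $U$. The algebra $\cO_{M(\mu)}$ has an exhaustive increasing filtration with graded pieces $\Sym^j(K^\vee[1])$. At a point $x\oplus\cO_z$, the complex $K$ is the sum of a complex of weight $0$ and of $\Hom(F,\cO_z)$. The latter has dimension $f$, degree $0$ and weight $1$. So it contributes exterior powers, and $\Sym^j(K^\vee[1])$ has weights in $[-f,0]$.

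By Lemma \ref{gen}, on a chart $\cG$ lies in the subcategory generated by the structure sheaf. By the same lemma, on a chart $\cF$ is built by shifts and colimits from the $V_\chi$ with $\chi\in[l-f,l]^N$.

\emph{Step 2: local cohomology.} Assume $l\leq s$. Let $U_{\leq k}$ be the open substack where $Q_{\rm tor}$ has length at most $k$. Write $\Filt_k^-=p^{-1}(U_{\le k})$, and let $\Theta_k\subset\Tor_k\times M^-$ be the preimage of $U_k^-$. By Proposition \ref{charts}, the map $p:\Filt_k^-\to U_{\leq k}$ is locally a base change of $\cS_k^-\to\cY_{\leq k}$. So it is a closed immersion with complement $U_{\le k-1}$, and $p_*\cO$ is perfect. Hence $p^!=p^*(-)\otimes p^!\cO$, and this functor commutes with base change. Consider the natural maps
\begin{equation}\label{gl}
R\Gamma_{\Filt_k^-}(U_{\leq k},\cF)\longleftarrow R\Gamma(\Filt_k^-,p^!\cF)\longrightarrow R\Gamma(\Theta_k,\sigma^*p^!\cF).
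\end{equation}
On a chart all three terms commute with colimits in $\cF$. For $V_\chi$ they are base changes of the terms in Lemma \ref{loccoh}. So both maps are isomorphisms on charts, and by descent on $U$.

If $l<s$, the same argument shows that the terms vanish for $k>0$, and so $\bH=\bH^-_0$. If $l=s$, the open substacks $U_{\le k}$ give a finite filtration of $\bH$ with graded pieces \eqref{gl}.

\emph{Step 3: the normal bundle.} We claim that $p^!\cO=\det\Ext^1(T,Q')[-ks]$. By base change we may take for $B$ the stack of all pairs $(C,E)$. Then $M$ is smooth over the smooth stack of pairs $(C,Q)$. Indeed, the relative tangent complex is $\RHom(E,S)[1]$, and $\Ext^2(E,S)=0$ because $\operatorname{coker}\varphi$ has finite support. The map $\gr$ is also smooth: its fibres are given by $\RHom(S',T)$, with $S'$ the fibre of $E\to Q'$, and this complex lies in degrees $-1$ and $0$. So $p$ is a closed immersion of smooth stacks. Its tangent complex is $\RHom(T,Q')=\Ext^1(T,Q')[-1]$, which proves the claim.

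For a vector bundle $\mathcal V$ on the curve we have
\begin{equation}\label{norm}
\det\pi_*(T\otimes\mathcal V)\cong(\det\pi_*T)^{\operatorname{rk}\mathcal V}\otimes\Nm(\det\mathcal V).
\end{equation}
To see this, work on the smooth universal stack and trivialize $\mathcal V$ near the support of $T$. A change of trivialization $g$ multiplies both sides by the norm of $\det g$. By Serre duality and \eqref{norm}, on $\Theta_k$ we get
\[
\sigma^*p^!\cO=(\det\pi_*T)^{-s}\otimes\Nm(\det Q\otimes\omega^{-s})[-ks].
\]

\emph{Step 4: the level $l=s$.} At $x\oplus T$ the section $\varphi\mu$ has zero component in $\Hom(F,T)$. So $\sigma^*p^*\cF$ has a finite filtration whose graded pieces are the push-forwards from $\Tor_k\times M(\mu)$ of
\begin{equation}\label{pieces}
\cD^l\otimes(p\sigma)^*\cG\otimes(\det\pi_*T)^l\otimes\textstyle\bigwedge^i\Hom(F,T)^\vee[i],\qquad0\leq i\leq kf .
\end{equation}
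The scalar automorphisms of $T$ act on \eqref{pieces} with weight $kl-i$, and on $\sigma^*p^!\cO$ with weight $-ks$. For $l=s$, only $i=0$ contributes to cohomology, and the powers of $\det\pi_*T$ cancel.

Restriction along $D\mapsto\cO_D$ then maps the remaining term to $\bH_k^-$. To check that this is an isomorphism, we may work on a chart and take $\cG=\cO$. There it holds because $\cT_k\to\bA^{(k)}$ pushes $\cO$ forward to $\cO$. This proves the second statement.

\emph{Step 5: the other side.} Transport $\cF$ by \eqref{dual}. Its weights become $[-l,f-l]$, and $s$ is replaced by $r$. So Steps 2 and 3 apply when $l\geq f-r$, and they give $\bH=\bH_0^+$ when $l>f-r$.

The duality sends a summand $T$ to $T^D=\mathcal Ext^1(T,\cO)$. So the normal bundle at $x\oplus T$, for $x\in M^+$, is $\Ext^1(T^D,S^\vee)=\Hom(S,T)$. Its determinant is $(\det\pi_*T)^r\otimes\Nm(\det S^{-1})$, and the shift is $[-kr]$. For $l=f-r$, only the piece $i=kf$ of \eqref{pieces} contributes. By \eqref{norm},
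\[
\textstyle\bigwedge^{kf}\Hom(F,T)^\vee=(\det\pi_*T)^{-f}\otimes\Nm(\det F).
\]
The powers of $\det\pi_*T$ cancel again, and we obtain $\bH_k^+$ as in Step 4.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mathfrak W=[(W\oplus\Hom(F,E))/H]$. Let $B$ be the derived stack of maps to $\mathfrak W$ from prestable curves of genus $g$ with $m$ markings. Its universal curve carries $E$, $F$ and $\mu$. The variety $X$ is open in the locus $\{\operatorname{im}\mu\subset S\}$ of the Grassmann bundle $Gr(r,E)$ over $\mathfrak W$. Choose an open substack $\widetilde X\subset Gr(r,E)$ which meets this locus in $X$.

The stability character gives a line bundle $L_\theta$ on the universal curve over $M$. It is a power of $\det Q$ times a line bundle coming from $\mathfrak W$. Define $U\subset M$ by three conditions:
\begin{itemize}
\item the class is $\beta$;
\item outside a finite subset of $C^\circ$, the pair $(Q,\varphi)$ defines a map to $\widetilde X$;
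\item $\omega_{\log}\otimes L_\theta^\epsilon$ is ample for all small $\epsilon>0$.
\end{itemize}
These conditions are open, and each holds for $x$ if and only if it holds for $x^\ps$. So $U$ is saturated. By the definition of stable quasimaps, $U^\pm(\mu)=\cQ^{0+}_{g,m}(X^\pm,\beta)$. These two stacks are of finite type \cite{CKM}. So we may shrink $U$ to a quasi-compact saturated open substack containing both.

The evaluation maps to $X$ are defined on all of $U(\mu)$. Hence $\cG\otimes\cD^{E,l}$ extends to a perfect complex of weight $0$ on $U(\mu)$. The triangle $S\to E\to Q$ gives
\[
\cD^{S,l}=\cD^l\otimes\cD^{E,l}=\cD^{Q,-l}\otimes\cD^{E,l}.
\]
Now apply Theorem \ref{level}.
\end{proof}

\begin{Remark}
Take $C=\bP^1$ marked at $\infty$, $E=\cO^n$ and $F=0$. Let $q$ be the cotangent character at $0$. Let $\cG$ be $ev_\infty^*$ of the structure sheaf of a torus fixed point, twisted by $(\det Q)^{-l}$. By torus localization, the characters of $\bH_0^\pm$ in degree $d$ are the restrictions of the two $I$-functions of \cite{DW} to that point.

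Here $C^{(k)}=\bA^{(k)}$ contributes $1/(q;q)_k$. At a fixed point of degree $d-k$ we have $\det Q|_0=q^{-(d-k)}\det Q|_\infty$ and $\det S|_0=q^{d-k}\det S|_\infty$. So $\bH^-_k$ and $\bH^+_k$ give the $I$-functions in degree $d-k$, multiplied respectively by
\[
\frac{(-1)^{ks}\,(\det Q|_\infty)^k}{(q;q)_k\,q^{k(d-k+s)}}\qquad\text{and}\qquad\frac{(-1)^{kr}}{(q;q)_k\,q^{k(d-k)}\,(\det S|_\infty)^k}.
\]
These are the coefficients $C_k(n-r,d)$ and $D_k(r,d)$ of \cite{DW}. They are nonzero, so the interval in Theorem \ref{B} cannot be enlarged in general.
\end{Remark}

\begin{Remark}
For $f=n$ the two boundary levels coincide. Theorem \ref{level} then gives two filtrations of one complex, one built from each quasimap space. This is the situation of Aharony duality \cite{Ah}, where the dual theory has two extra singlet fields.
\end{Remark}

\subsection{Flag varieties}

\begin{proof}[Proof of Theorem \ref{C}]
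For a flag of vector spaces $0=S_0\subset\dots\subset S_h=E$, write $[i,j]=S_j/S_{i-1}$, so that $[i+1,i]=0$. Start from the chain $[1,1]\to[1,2]\to\dots\to[1,h]$. Run through the pairs $i<j$ in lexicographic order. Just before step $(i,j)$ the chain is
\[
[i+1,i+1]\to\dots\to[i+1,j-1]\leftarrow[i,j-1]\to[i,j]\to\dots\to[i,h]\leftarrow\dots\leftarrow[1,h].
\]
The step replaces the source $[i,j-1]$ by the sink $[i+1,j]$, using the exact sequence
\begin{equation}\label{refl}
0\to[i,j-1]\to[i+1,j-1]\oplus[i,j]\to[i+1,j]\to0 .
\end{equation}
This is the usual reflection functor. After the last step the chain is $[h,h]\leftarrow\dots\leftarrow[1,h]$. Coming from a flag is an open condition on the first chain, and by \eqref{refl} it is open at every stage.

At each stage, consider the derived stack of chains of vector bundles on $C$ with $[1,h]=E$ which come from a flag at the generic point. Record the degrees by the vector $\vec d$ with $\deg[i,j]=d_{i-1}-d_j$, where $d_0=\deg E$ and $d_h=0$. The first of these stacks is $\Fl^+_{\vec d}$ and the last is $\Fl^-_{\vec d}$.

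For step $(i,j)$, let $B$ be the stack of chains with the vertex $[i,j-1]$ deleted. Use the middle term of \eqref{refl} in place of $E$. The stacks before and after the step are then $U^+$ and $U^-$, where $U$ is defined by the degrees and by a condition at the generic point of $C$. So $U$ is saturated, and $\delta=n_i-n_j\geq0$.

The piece $U^-_{\vec k}$ is a product of $\delta$ symmetric powers with the stack of the next stage. In that stack the degree of $[i+1,j]$ is lowered by $|\vec k|$ and the other degrees are unchanged. This replaces $\vec d$ by $\vec d-|\vec k|\,\alpha_{ij}$.

The scheme $\Fl^+_{\vec d}$ is quasi-compact. By the observation after Proposition \ref{charts}, so are all stacks that occur. Apply Theorem \ref{main}(c) at each step, including in $B$ the symmetric powers already produced. This gives the decomposition. If all $n_i$ are equal, every step is an equivalence.
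\end{proof}

\end{document}
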